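\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumerate}

\numberwithin{equation}{section}

\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclarePairedDelimiter{\abs}{|}{|}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\per}{{\mathrm{per}}}
\newcommand{\loc}{{\mathrm{loc}}}
\newcommand{\dH}{d_{\mathrm H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Multi-particle localization beyond short-range interactions}
\author{Claude}
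\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 82B44; Secondary 35J10, 47B80, 81V70}
\keywords{Anderson localization, interacting particles, Coulomb interaction, band edges, unique continuation, large deviations}

\begin{document}

\begin{abstract}
 We prove dynamical localization for any fixed number of interacting particles in a continuum alloy-type random potential when the
 pair interaction decays like an arbitrary power of the distance. This includes the attractive and the repulsive Coulomb
 interaction, with its singularity and at any strength. Localization holds near the bottom of the spectrum and near both edges of
 every spectral gap. The proof builds on a trade between unique continuation and large deviations that Seelmann and T\"aufer used
 for one particle. This trade gives an initial scale estimate without Floquet theory. Used a second time, it shows that the
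 resonances caused by the tail of the interaction are too sparse to carry transport.
\end{abstract}

\maketitle

\section{Introduction and results}
\label{sec:intro}

Anderson predicted in 1958 that disorder can bring a single electron to rest~\cite{And58}. For one particle in an alloy-type
potential this is now a theorem near every edge of the spectrum, see~\cite{Sto01,ST20} and the references there. Electrons interact,
however, and it is natural to ask whether localization survives the interaction. For a fixed number $N$ of particles the standard
model is
\begin{equation}
 \label{eq:H}
 H_\omega = \sum_{i=1}^N \bigl( -\Delta_i + V_\per(x_i) + V_\omega(x_i) \bigr) + \sum_{i<k} U_{ik}(x_i - x_k),
 \quad
 V_\omega = \sum_{j \in \ZZ^d} \omega_j u(\cdot - j),
\end{equation}
in $L^2(\RR^{Nd})$. For charged particles, $U_{ik}(z)$ is the Coulomb potential $q_i q_k / \abs{z}_2$.

Since all particles see the same random variables, distant regions of configuration space need not be independent. Decay is
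therefore measured in the \emph{Hausdorff distance} of configurations~\cite{AW09},
\[
 \dH(x,y) = \max \Bigl\{ \max_i \min_k \abs{x_i - y_k},\ \max_k \min_i \abs{x_i - y_k} \Bigr\}.
\]
We speak of \emph{dynamical localization} in a set $I$ of energies if the kernels of all bounded functions of $H_\omega$ supported
in $I$ decay rapidly in $\dH$, in expectation.

Multi-particle localization was first proved on the lattice, for interactions of finite range, by Chulaevsky and
Suhov~\cite{CS09a,CS09b} and by Aizenman and Warzel~\cite{AW09}; see also~\cite{KN13} and the monograph~\cite{CS14}. In the
continuum it was obtained near the bottom of the spectrum, for repulsive interactions of finite range, in~\cite{CBS11,KN15}.
Interactions of infinite range with sub-exponential decay are treated in~\cite{FW15,CS17}. For power decay, the only result known to
us is that of Fauser and Warzel~\cite{FW15}. There the exponent has to be large, and it limits the number of particles. To our
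knowledge, the Coulomb interaction has remained open even for two particles.

Two difficulties arise. The first is the tail of the interaction. The known proofs proceed by induction on $N$ and regard two distant
groups of particles as a perturbation of two independent systems. The perturbation is harmless unless the energy is nearly resonant.
For an interaction decaying like $\abs{z}^{-\gamma}$, this simple argument excludes resonances only up to a probability of order
$D^{-\gamma}$, where $D$ is the distance between the groups. The induction on scales requires a much higher power.

The second difficulty is the initial scale estimate. At the bottom of the spectrum, a repulsive interaction can be dropped, and one
is left with one-particle Lifshitz tails. For attractive interactions, or at internal band edges, there is no such comparison. The
Floquet theory behind internal Lifshitz tails is not available either, because the interaction is not periodic in each particle.

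Our main result, Theorem~\ref{thm:main}, overcomes both difficulties. It gives localization near all spectral edges, for every $N$
and every $\gamma > 0$. The starting point is an idea of Seelmann and T\"aufer~\cite{ST20}; a related argument at the bottom of the
spectrum appears in~\cite[Section~4.5]{RM12}. They do not ask that all coupling constants in a box be favourable, but only an
equidistributed set of them. This has overwhelming probability, and unique continuation turns such a set into a shift of the band
edge. We use this principle twice: once for the initial scale estimate, and once for the resonances between distant groups.

Sections~\ref{subsec:model} and~\ref{subsec:result} describe the model and the result. Section~\ref{sec:fixed} states the core of the
argument, a resolvent estimate at fixed energy, which is proved in Section~\ref{sec:proof}. Section~\ref{sec:dynamical} derives
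Theorem~\ref{thm:main} from it.

\subsection{The model}
\label{subsec:model}

Let $d, N \geq 1$. We use $\abs{\,\cdot\,}$ for the maximum norm, $B_r(z)$ for Euclidean balls in $\RR^d$, and $\chi_S$ for
indicator functions. If $x$ is a lattice point, $\chi_x$ is the indicator of the unit cube centered at $x$. Our hypotheses
on~\eqref{eq:H} are the following.

\begin{enumerate}[({H}1)]
 \item
 The potential $V_\per$ is real, bounded, and $\ZZ^d$-periodic. The function $u$ is bounded, has compact support, and satisfies
 $u \geq c_0 \chi_{B_{r_0}(0)}$ for some $c_0 > 0$ and $r_0 \in (0,1/2)$.
 \item
 The $\omega_j$ are independent with a common law $\mu$. Its support is $[0,1]$, and there is $\tau \in (0,1]$ such that
 $\mu([t,t+s]) \leq C_\mu s^\tau$ for all $t \in \RR$ and $s > 0$.
 \item
 The $U_{ik} \colon \RR^d \to \RR$ are measurable, and there are $0 < \gamma \leq \beta < 2$ with
 \[
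  \abs{U_{ik}(z)} \leq C_U \bigl( \abs{z}^{-\gamma} + \abs{z}^{-\beta} \bigr), \qquad z \neq 0.
 \]
 If $d = 1$, the $U_{ik}$ are also bounded.
\end{enumerate}

Nothing is assumed about the sign or the size of the interaction. For $d \geq 2$, the Coulomb potential satisfies (H3) with
$\gamma = \beta = 1$. The potential in~\eqref{eq:H} is infinitesimally form bounded with respect to $-\Delta$, and $H_\omega$ is
defined as a form sum. Its spectrum is almost surely equal to a deterministic set $\Sigma$, see Lemma~\ref{lem:spectrum}.

\subsection{Main results}
\label{subsec:result}

\begin{theorem}[Dynamical localization near all band edges]
 \label{thm:main}
 Assume (H1), (H2), and (H3), and let $E_0 \in \RR$. Then there are $\eps, \zeta, C > 0$ such that, with
 \[
  I := \{ E \in \Sigma \colon E \leq E_0,\ \dist(E, \RR \setminus \Sigma) < \eps \},
 \]
 we have for all $x,y \in \ZZ^{Nd}$
 \begin{equation}
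  \label{eq:main}
  \EE \Bigl[ \sup_{\norm{f}_\infty \leq 1} \norm{ \chi_x f(H_\omega) \chi_I(H_\omega) \chi_y } \Bigr]
  \leq C \ee^{- \dH(x,y)^\zeta},
 \end{equation}
 where $f$ runs over Borel functions. In particular,
 \begin{equation}
  \label{eq:moments}
  \EE \Bigl[ \sup_{t \in \RR} \norm{ \abs{X}^q \ee^{-\mathrm{i} t H_\omega} \chi_I(H_\omega) \chi_y } \Bigr] < \infty
 \end{equation}
 for all $q > 0$ and $y \in \ZZ^{Nd}$, where $X$ is the position operator. Almost surely, $\Ran \chi_I(H_\omega)$ has an
 orthonormal basis of eigenfunctions with stretched exponential decay.
\end{theorem}

The set $I$ contains intervals of positive length arbitrarily close to each edge of $\Sigma$ below $E_0$, see
Remark~\ref{rem:nonempty}. The constants depend on $N$, and we make no claim about positive particle density.

\begin{remark}
 If all $U_{ik}$ equal one even function $U$, then $H_\omega$ commutes with permutations of the particles. Hence~\eqref{eq:moments}
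 and the pure point spectrum in $I$ pass to bosons and fermions. If also $U \geq 0$, the spectrum begins in both cases at
 $\inf \Sigma$, which is $N$ times the infimum of the one-particle spectrum. To see this, (anti)symmetrize a product of widely
 separated one-particle trial functions. Thus $N$ electrons with Coulomb repulsion are localized near their lowest energy.
\end{remark}

We now explain how the tail of the interaction is handled. Consider a cube of size $l$ in configuration space in which two groups of
particles are at distance $l^M$, and look at its subcubes of size $l^{1/3}$. By induction on $N$, such a subcube can be bad only
through a resonance between the groups. The probability of a resonance is a fixed negative power of $l$, which is not small enough.
We therefore allow resonances to occur.

Unique continuation shows that the random variables seen by \emph{one} particle suffice to destroy a resonance, whatever the other
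variables are. Hence a sequence of $K$ resonant subcubes, each of which puts some particle into a new region, has probability at most
$\ee^{-K}$. If there is no such sequence, the resonances leave a wide annulus untouched, and the resolvent decays across it. Taking
$K$ to be a small power of $l$ turns the weak power bound into a stretched exponential one.

\section{A resolvent estimate at fixed energy}
\label{sec:fixed}

For a non-empty set $J \subset \{1,\dots,N\}$ with $n$ elements, let $H_\omega^J$ be the operator~\eqref{eq:H} for the particles in
$J$. It acts in $L^2(\RR^{nd})$, whose variable we write as $x = (x_i)_{i \in J}$. We put
\[
 \Sigma_J := \overline{ \bigcup\nolimits_{\omega \in [0,1]^{\ZZ^d}} \sigma(H_\omega^J) },
 \qquad
 \Sigma := \Sigma_{\{1,\dots,N\}}.
\]

\begin{lemma}
 \label{lem:spectrum}
 Almost surely $\sigma(H_\omega^J) = \Sigma_J$. If $A$ and $B$ are disjoint and non-empty, then
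 $\Sigma_A + \Sigma_B \subset \Sigma_{A \cup B}$.
\end{lemma}

\begin{proof}
 Let $\lambda \in \sigma(H_{\omega'}^J)$ and $\delta > 0$. Cutting off a Weyl function with a slowly varying function gives a
 normalized, compactly supported $\varphi$ with $\norm{(H_{\omega'}^J - \lambda)\varphi} < \delta$. This inequality involves finitely
 many $\omega_j'$. The operator is covariant under translating all particles by the same lattice vector. By (H2) and the
 Borel--Cantelli lemma, almost surely some translate of $\omega$ is $\delta$-close to $\omega'$ on these sites. Applying this to a
 countable dense set of $\lambda$ and a sequence $\delta \to 0$ proves the first claim.

 For the second, take such functions for $A$ and for $B$, and translate one of them far away. The two configurations then concern
 disjoint sets of sites and can be combined into one. The interaction between $A$ and $B$ is arbitrarily small on the support of the
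 tensor product, which is therefore an approximate eigenfunction for the sum of the energies.
\end{proof}

For $x \in \ZZ^{nd}$ and $L \in \NN_0$, let $\Lambda_L(x) := \{ y \colon \abs{y-x} < L + 1/2 \}$. Let $\Gamma_{L,x}$ be the indicator
of $\Lambda_L(x) \setminus \Lambda_{L-1}(x)$, and let $H_{L,x}^J$ be the Dirichlet restriction of $H_\omega^J$ to $\Lambda_L(x)$. We
write
\[
 G_{L,x}^J(E) := (H_{L,x}^J - E)^{-1},
 \qquad
 g_{L,x}^J(E) := \norm{ \chi_x G_{L,x}^J(E) \Gamma_{L,x} },
\]
with $g_{L,x}^J(E) := \infty$ if $E$ is an eigenvalue. Fix $\rho \in \NN$ with $\supp u \subset [-\rho,\rho]^d$. Then $H_{L,x}^J$
depends only on those $\omega_j$ with $\abs{j - x_i} \leq L + \rho$ for some $i \in J$. Finally, let
\[
 \cE_J(E_0,\eps) := \{ E \leq E_0 \colon \dist(E, \RR \setminus \Sigma_J) < \eps \}.
\]

\begin{theorem}[Resolvent decay at fixed energy]
 \label{thm:fixed}
 Assume (H1), (H2), and (H3). For every $J$ and $E_0$ there are $\eps, \zeta, L_0 > 0$ such that
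 \[
  \PP \bigl[ g_{L,x}^J(E) > \exp(-L^\zeta) \bigr] \leq \exp(-L^\zeta)
 \]
 for all $L \geq L_0$, $x \in \ZZ^{nd}$, and $E \in \cE_J(E_0,\eps)$.
\end{theorem}

The set $\cE_J(E_0,\eps)$ includes the gaps and all edges below $E_0$ at once. In view of Lemma~\ref{lem:spectrum}, this is what makes
an induction on $J$ possible.

We collect some standard tools, and drop $J$ from the notation when it is fixed. Constants $C, c > 0$ depend only on the model and on
$E_0$, unless indicated otherwise. They are uniform in $E \leq E_0$ and in $\omega \in [-1,1]^{\ZZ^d}$. As $E_0$ is arbitrary, every
statement below may also be used with a different value of $E_0$.

The total potential $V$ of $H_\omega$ satisfies
$\langle \psi, \abs{V} \psi \rangle \leq \frac12 \norm{\nabla \psi}^2 + C \norm{\psi}^2$. By comparison with the Laplacian, the
eigenvalues of $H_{L,x}$, in increasing order, obey
\begin{equation}
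 \label{eq:weyl}
 \lambda_k(H_{L,x}) > E_0 \quad \text{for } k > C L^{nd}.
\end{equation}
Let $H$ be $H_\omega$ or one of its Dirichlet restrictions, and let $\dist(E,\sigma(H)) \geq \delta$ with $\delta \in (0,1]$. The
Combes--Thomas estimate, see~\cite{GK03}, states that for measurable sets $S$ and $S'$
\begin{equation}
 \label{eq:CT}
 \norm{ \chi_S (H-E)^{-1} \chi_{S'} } \leq C \delta^{-1} \ee^{-c \delta \dist(S,S')}.
\end{equation}

Suppose that $\psi \in H^1_\loc$ satisfies $(-\Delta + V - E)\psi = f$ weakly in an open set. For a real cut-off function $\phi$
supported there, testing with $\phi^2 \psi$ gives
\begin{equation}
 \label{eq:cacc}
 \norm{\nabla(\phi\psi)} \leq C \bigl( \norm{\phi\psi} + \norm{\psi \nabla\phi} + \norm{\phi f} \bigr).
\end{equation}
If $\psi$ is in the domain of a Dirichlet restriction, the support of $\phi$ may cross the boundary.

Now let the open set be $\Lambda_L(x)$ with $L \geq 2$, and let $\psi, f \in L^2(\Lambda_L(x))$. Choose $\phi$ equal to $1$ where
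$\abs{y-x} \leq L - 1/4$ and to $0$ where $\abs{y-x} \geq L + 1/4$. Then $\phi\psi$ lies in the domains of $H_{L,x}$ and $H_\omega$.
For either operator $H$, we obtain from~\eqref{eq:cacc} that
\begin{equation}
 \label{eq:cutoff}
 (H - E)(\phi\psi) = \phi f + h, \quad h = \Gamma_{L,x} h, \quad
 \norm{h} \leq C \bigl( \norm{\Gamma_{L,x}\psi} + \norm{f} \bigr).
\end{equation}
If $f = 0$, we call $\psi$ a \emph{solution in $\Lambda_L(x)$}. For solutions, \eqref{eq:cutoff} and~\eqref{eq:CT} yield
\begin{align}
 \norm{\chi_x \psi} &\leq C g_{L,x}(E) \norm{\Gamma_{L,x} \psi}
 && \text{if } E \notin \sigma(H_{L,x}), \label{eq:geo} \\
 \norm{\chi_x \psi} &\leq C \delta^{-1} \ee^{-c\delta L} \norm{\psi}_{L^2(\Lambda_L(x))}
 && \text{if } \dist(E,\sigma(H_\omega)) \geq \delta. \label{eq:gapdecay}
\end{align}

\section{Proof of Theorem~\ref{thm:fixed}}
\label{sec:proof}

Throughout, $J$ and $E_0$ are fixed. We call $\Lambda_L(x)$ \emph{good} (at the energy $E$) if $g_{L,x}(E) \leq L^{-nd-1}$.

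We begin with a scale-free unique continuation principle. For bounded potentials, versions with explicit constants are
in~\cite{RMV13,Kle13,NTTV18}. We need to allow Coulomb singularities, but we do not need to know the constant, so a compactness
argument suffices.

\begin{proposition}[Unique continuation]
 \label{prop:UCP}
 For every $l \in \NN_0$ there is $C_l$ with the following property. Let $Z \subset \ZZ^d$ meet $\{ j \colon \abs{j-z} \leq l \}$
 for every $z \in \ZZ^d$. Let $i \in J$ and
 \[
  S := \Bigl\{ y \in \RR^{nd} \colon y_i \in \bigcup_{j \in Z} B_{r_0}(j) \Bigr\}.
 \]
 Let $H = H_\omega$; if $l = 0$, we also allow $H = H_{L,x}$. Then, for all $\omega \in [-1,1]^{\ZZ^d}$, $E \leq E_0$, and $\psi$ in
 the domain of $H$,
 \[
  \norm{\psi} \leq C_l \bigl( \norm{\chi_S \psi} + \norm{(H-E)\psi} \bigr).
 \]
\end{proposition}

\begin{proof}
 The claim is trivial if $E \leq \inf\sigma(H) - 1$, so we may restrict $E$ to a compact interval. Let $O$ be the set on which $H$
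 acts. Extend $\psi$ and $f := (H-E)\psi$ by zero, and put $\alpha := \frac12 (2l+5)^{-nd}$. It is enough to show, for
 $y \in O \cap \ZZ^{nd}$ and $Q := \Lambda_{l+2}(y)$, that
 \begin{equation}
  \label{eq:local}
  \norm{\chi_y \psi}^2 \leq \alpha \norm{\chi_Q \psi}^2 + C_l \bigl( \norm{\chi_{Q \cap S} \psi}^2 + \norm{\chi_Q f}^2 \bigr),
 \end{equation}
 since we can then sum over $y$ and absorb the first term.

 Suppose that~\eqref{eq:local} holds with no constant. We then find a sequence of data, indexed by $k$ and with centers $y^k$, such
 that
 \[
  \norm{\chi_{Q_k} \psi_k} = 1, \quad \norm{\chi_{y^k} \psi_k}^2 > \alpha, \quad
  \norm{\chi_{Q_k \cap S_k} \psi_k} + \norm{\chi_{Q_k} f_k} \to 0.
 \]
 Translate $y^k$ to the origin. After passing to a subsequence, the following hold. The energies converge to some $E$. The set
 $O_k \cap \Lambda_{l+1}(0)$ is a fixed open box $O' \supset \Lambda_0(0)$. All $S_k$ contain one non-empty open subset of $O'$. For
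 each pair of particles $a \neq b$, the integer vector $y_a^k - y_b^k$ is constant or tends to infinity.

 If $d \geq 2$, let $\mathcal C$ be the union of the affine subspaces $\{ w \colon w_a - w_b = y_b^k - y_a^k \}$ over the pairs for
 which this vector is constant. If $d = 1$, let $\mathcal C = \emptyset$. The subspaces have codimension $d \geq 2$, so
 $O' \setminus \mathcal C$ is connected. On compact subsets of $O' \setminus \mathcal C$, the translated potentials are uniformly
 bounded for large $k$. We may thus assume that they converge, locally in the weak-$*$ sense, to some
 $V_\infty \in L^\infty_\loc(O' \setminus \mathcal C)$.

 By~\eqref{eq:cacc} and Rellich's theorem, we may also assume that $\psi_k \to \psi$ in $L^2(\Lambda_{l+1}(0))$. Then
 $(-\Delta + V_\infty - E)\psi = 0$ in $O' \setminus \mathcal C$, so $\psi \in H^2_\loc$ there, and $\psi$ vanishes on a non-empty
 open subset. The classical unique continuation theorem for locally bounded potentials, see
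 \cite[Appendix to Section~XIII.13]{RS78}, gives $\psi = 0$ in $O'$. This contradicts $\norm{\chi_0 \psi}^2 \geq \alpha$.
\end{proof}

The first consequence is a Wegner estimate that uses only the variables seen by one particle. An estimate of this kind for bounded
interactions is in~\cite{KN15}. The monotonicity argument is Stollmann's~\cite{Sto00}.

\begin{lemma}
 \label{lem:wegner}
 For all $i \in J$, $L \in \NN$, $x \in \ZZ^{nd}$, $E \leq E_0$, and $\delta \in (0,1]$,
 \[
  \PP \bigl[ \dist(E,\sigma(H_{L,x})) \leq \delta \bigm| \omega_j \colon \abs{j - x_i} > L + \rho \bigr]
  \leq C L^{(n+1)d} \delta^\tau,
 \]
 uniformly in the values of the conditioned variables.
\end{lemma}

\begin{proof}
 Let $\mathbf 1$ be the indicator of $T := \{ j \in \ZZ^d \colon \abs{j-x_i} \leq L + \rho \}$, and write $\lambda_k(\omega)$ for the
 eigenvalues. Replacing $\omega$ by $\omega - s\mathbf 1$ subtracts $sW$ from the operator. Here $W$ is bounded, and
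 $W \geq c_0 \chi_S$ on the cube, with $S$ as in Proposition~\ref{prop:UCP} for $Z = \ZZ^d$. That proposition gives
 $\langle \psi, W\psi \rangle \geq \kappa > 0$ for all normalized eigenfunctions with eigenvalue at most $E_0 + 1$.

 We may assume that $t := 3\delta/\kappa \leq 1$. By the Hellmann--Feynman formula, $\lambda_k(\omega) \leq E + \delta$ implies
 $\lambda_k(\omega - t\mathbf 1) < E - \delta$. Hence, with probabilities taken over the variables in $T$,
 \[
  \PP [ \abs{\lambda_k(\omega) - E} \leq \delta ]
  \leq \PP [ \lambda_k(\omega - t\mathbf 1) < E - \delta ] - \PP [ \lambda_k(\omega) < E - \delta ].
 \]
 Perform the shift one coordinate at a time. Since $\lambda_k$ is nondecreasing in each $\omega_j$, the condition
 $\lambda_k < E - \delta$ restricts $\omega_j$ to a half-line when the other variables are fixed. Each step therefore changes the
 probability by at most $C_\mu t^\tau$. There are $\#T \leq CL^d$ steps and, by~\eqref{eq:weyl}, at most $CL^{nd}$ relevant $k$.
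\end{proof}

The second consequence is that an equidistributed set of favourable sites widens every gap.

\begin{lemma}
 \label{lem:gap}
 Let $l \in \NN_0$, $\eta \in (0,1/2]$, and $\omega \in [0,1]^{\ZZ^d}$. Suppose that
 $Z := \{ j \colon \eta \leq \omega_j \leq 1 - \eta \}$ meets $\{ j \colon \abs{j-z} \leq l \}$ for every $z \in \ZZ^d$. Then there
 is $c_l > 0$, independent of $\eta$ and $\omega$, such that
 \[
  \dist(E', \sigma(H_\omega)) \geq c_l \eta
  \quad \text{for all } E' \notin \Sigma_J \text{ with } E' \leq E_0 + 1.
 \]
\end{lemma}

\begin{proof}
 Let $R := (H_\omega - E')^{-1}$ and $W := \eta \sum_{i \in J} \sum_{j \in Z} u(x_i - j)$, so that
 $c_0 \eta \chi_S \leq W \leq C$. For $t \in [-1,1]$, the operator $H_\omega + tW$ belongs to a configuration in $[0,1]^{\ZZ^d}$.
 Thus $E'$ is not in its spectrum, and $1 + t W^{1/2} R W^{1/2}$ is invertible. By self-adjointness,
 $\norm{W^{1/2} R W^{1/2}} \leq 1$.

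 With constants depending on $l$, Proposition~\ref{prop:UCP} gives
 \[
  \norm{Rf} \leq C \bigl( \eta^{-1/2} \norm{W^{1/2} R f} + \norm{f} \bigr)
 \]
 for all $f$. Taking $f$ in the range of $W^{1/2}$ shows $\norm{W^{1/2} R} = \norm{R W^{1/2}} \leq C\eta^{-1/2}$. Inserting this into
 the same inequality gives $\norm{R} \leq C \eta^{-1}$.
\end{proof}

\begin{remark}
 \label{rem:nonempty}
 Let $b < E_0$ be a boundary point of $\Sigma_J$, and let $\eta$ be small. Choose $\omega$ with
 $\dist(b,\sigma(H_\omega)) \leq \eta$ and replace each $\omega_j$ by $\eta + (1-2\eta)\omega_j$. The new operator has a spectral
 point within $C\eta$ of $b$. By Lemma~\ref{lem:gap}, an interval of radius $c\eta$ around this point lies in $\Sigma_J$.
\end{remark}

\begin{proposition}[Initial scale estimate]
 \label{prop:ISE}
 For every $p > 0$ and all sufficiently large $L$, we have
 \[
  \PP [ \Lambda_L(x) \text{ is not good} ] \leq L^{-p}
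 \]
 for all $x \in \ZZ^{nd}$ and $E \in \cE_J(E_0, L^{-1/2})$.
\end{proposition}

\begin{proof}
 Put $\eta := L^{-1/4}$ and fix $l$ with $(2l+1)^d \tau/4 \geq p + d + 1$. Constants in this proof may depend on $l$. Let
 $\tilde\omega_j := \omega_j$ if $\abs{j-x_i} \leq L + \rho$ for some $i$, and $\tilde\omega_j := 1/2$ otherwise. This does not
 change the potential on $\Lambda_L(x)$. By independence and a union bound, $\tilde\omega$ violates the hypothesis of
 Lemma~\ref{lem:gap} with probability at most
 \[
  C L^d (2 C_\mu \eta^\tau)^{(2l+1)^d} \leq C L^{-p-1}.
 \]
 If the hypothesis holds, then $\dist(E,\sigma(H_{\tilde\omega})) \geq c_l \eta - L^{-1/2} \geq c_l \eta/2$.

 For every $f$, the function $G_{L,x}(E) \Gamma_{L,x} f$ is a solution in $\Lambda_{L-1}(x)$. Applying~\eqref{eq:gapdecay} with
 $\tilde\omega$, we get
 \[
  g_{L,x}(E) \leq C L^{1/4} \exp(-cL^{3/4}) \norm{G_{L,x}(E)}.
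 \]
 By Lemma~\ref{lem:wegner}, $\norm{G_{L,x}(E)} \leq \exp(L^{1/2})$ outside an event of probability at most $L^{-p-1}$. The claim
 follows.
\end{proof}

The next lemma is the large deviation step. It converts a power bound on conditional probabilities into a stretched exponential
bound.

\begin{lemma}
 \label{lem:amplify}
 There is $l_0$ such that the following holds. Let $l,r,L$ be integers with $l_0 \leq l \leq r \leq L^{1/2}$, and let
 $x \in \ZZ^{nd}$ and $E \leq E_0$. For each $y \in \ZZ^{nd}$ with $\abs{y-x} \leq L$, let $F_y$ be an event such that
 \begin{enumerate}[(i)]
  \item $F_y$ depends only on those $\omega_j$ with $\min_i \abs{j - y_i} \leq r$;
  \item $\PP [ F_y \mid \omega_j \colon \abs{j-y_i} > r ] \leq L^{-nd-1}$ almost surely, for every $i \in J$.
 \end{enumerate}
 Let $F$ be the event that, for some such $y$, the cube $\Lambda_l(y)$ is not good although $F_y$ does not occur. Then
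 \[
  \PP \bigl[ g_{L,x}(E) > \exp(-L^{1/9}) \bigr] \leq \exp(-L^{1/9}) + \PP[F].
 \]
\end{lemma}

\begin{proof}
 Put $K := \lceil L^{1/8} \rceil$ and $k := \lceil L^{1/4} \rceil$. Note that $L \geq l_0^2$ is large. Call a sequence
 $y^1, \dots, y^m$ of such points \emph{fresh} if each member has a component at distance more than $2r$ from all components of its
 predecessors.

 Let $y^m_i$ be this component of the last member. By (i), the events $F_{y^1}, \dots, F_{y^{m-1}}$ depend only on the $\omega_j$
 with $\abs{j - y_i^m} > r$. By (ii) and induction, $\PP[F_{y^1} \cap \dots \cap F_{y^m}] \leq L^{-(nd+1)m}$. So the probability that
 all events along some fresh sequence of length $K$ occur is at most
 \[
  \bigl( (2L+1)^{nd} L^{-nd-1} \bigr)^K \leq \ee^{-K}.
 \]
 By Lemma~\ref{lem:wegner}, we also have
 \begin{equation}
  \label{eq:nonres}
  \norm{G_{R,x}(E)} \leq \exp(L^{1/8}) \quad \text{for all integers } 1 \leq R \leq L
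 \end{equation}
 outside an event of probability $C L^{(n+1)d+1} \exp(-\tau L^{1/8})$. These two probabilities add up to at most $\exp(-L^{1/9})$.
 Fix $\omega$ outside both exceptional events and outside $F$.

 Take a fresh sequence along which all events occur and which cannot be extended. Its components form a set $Y \subset \ZZ^d$ with
 at most $nK$ points. If $F_y$ occurs, then every component of $y$ is within $2r$ of $Y$. Since $\abs{y-x} = \abs{y_i - x_i}$ for
 some $i$, the number $\abs{y-x}$ is then within $2r$ of one of the at most $n^2 K$ numbers $\abs{z - x_i}$, with $z \in Y$ and
 $i \in J$. Now
 \[
  n^2 K (4r + 2kl + 1) \leq C L^{7/8}.
 \]
 Hence there is an integer $R \in [L/3, 2L/3]$ such that no $F_y$ with $R - kl \leq \abs{y-x} \leq R + kl$ occurs. As
 $\omega \notin F$, all the corresponding cubes $\Lambda_l(y)$ are good. They are contained in $\Lambda_{L-1}(x)$.

 Let $\norm{f} = 1$ and $\psi := G_{L,x}(E) \Gamma_{L,x} f$. This is a solution in $\Lambda_{L-1}(x)$ with
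 $\norm{\psi} \leq \exp(L^{1/8})$. If $l_0$ is large, then~\eqref{eq:geo} gives, for each of the good cubes,
 \[
  \norm{\chi_y \psi} \leq \tfrac12 \max_{y' \in \ZZ^{nd},\ \abs{y'-y} = l} \norm{\chi_{y'} \psi}.
 \]
 Starting from any $y$ with $\abs{y-x} = R$, we can iterate this $k$ times and obtain $\norm{\chi_y\psi} \leq 2^{-k} \norm{\psi}$.
 Finally, \eqref{eq:geo} for $\Lambda_R(x)$ and~\eqref{eq:nonres} give
 \[
  \norm{\chi_x \psi} \leq C L^{nd} \, 2^{-k} \exp(2L^{1/8}) \leq \exp(-L^{1/9}). \qedhere
 \]
\end{proof}

Fix an integer
\begin{equation}
 \label{eq:M}
 M \geq \frac{4 \bigl( (2N+1)d + 2 \bigr)}{\gamma\tau}.
\end{equation}
We call $x \in \ZZ^{nd}$ \emph{$l$-split} if $J$ is the disjoint union of non-empty sets $A$ and $B$ with $\abs{x_a - x_b} > l^M$ for
all $a \in A$ and $b \in B$. If $x$ is not $l$-split, any two of its components are joined by a chain of steps of length at most
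$l^M$, and so are at distance at most $n l^M$. The next lemma is where the long range of the interaction is dealt with.

\begin{lemma}
 \label{lem:split}
 Let $n \geq 2$ and $E_1 := E_0 - \min_{B} \inf \Sigma_B$, where $B$ runs over the non-empty proper subsets of $J$. Suppose that
 Theorem~\ref{thm:fixed} holds for all these subsets, with $E_1$ in place of $E_0$ and with constants $\eps' \leq 1$ and
 $\zeta' \leq 1/9$. Then, for all sufficiently large $l$, all $l$-split $x$, and all $E \in \cE_J(E_0,\eps'/2)$,
 \[
  \PP [ \Lambda_l(x) \text{ is not good} ] \leq \exp(-l^{\zeta'/4}).
 \]
\end{lemma}

\begin{proof}
 Let $J = A \cup B$ be the splitting, put $s := \lfloor l^{1/3} \rfloor$, and let $y = (y_A,y_B) \in \ZZ^{nd}$ with
 $\abs{y-x} \leq l$. On $\Lambda_s(y)$ the two groups are at distance at least $l^M/2$. By (H3),
 \[
  H_{s,y}^J = H^0 + U, \qquad H^0 := H_{s,y_A}^A \otimes 1 + 1 \otimes H_{s,y_B}^B, \qquad \norm{U} \leq \theta^4,
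 \]
 where $\theta := C_1 l^{-\gamma M/4}$ with a suitable constant $C_1$. Moreover, $H_{s,y_A}^A$ and $H_{s,y_B}^B$ are independent. Define
 \[
  F_y := \{ \dist(E, \sigma(H_{s,y}^J)) \leq \theta \}.
 \]
 By~\eqref{eq:M}, $C s^{(n+1)d} \theta^\tau \leq l^{-nd-1}$ for large $l$. Lemma~\ref{lem:wegner} thus shows that these events
 satisfy the hypotheses of Lemma~\ref{lem:amplify}, with $(s, s+\rho, l)$ in place of $(l,r,L)$. We claim that
 \begin{equation}
  \label{eq:claim}
  \PP [ \Lambda_s(y) \text{ is not good and } F_y \text{ does not occur} ] \leq C s^{nd} \exp(-s^{\zeta'}).
 \end{equation}
 Granting this, Lemma~\ref{lem:amplify} bounds the probability that $\Lambda_l(x)$ is not good by
 $\exp(-l^{1/9}) + C l^{nd} s^{nd} \exp(-s^{\zeta'})$, which is at most $\exp(-l^{\zeta'/4})$ for large $l$.

 To prove~\eqref{eq:claim}, suppose that $F_y$ does not occur. Then $G^0 := (H^0 - E)^{-1}$ satisfies
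 \begin{equation}
  \label{eq:perturb}
  \norm{G^0} \leq 2\theta^{-1}, \qquad \norm{G_{s,y}^J(E) - G^0} \leq 2\theta^2 \leq \tfrac12 s^{-nd-1}.
 \end{equation}
 Write $\Gamma^A := \Gamma_{s,y_A}$ and $\Gamma^B := \Gamma_{s,y_B}$. Since
 $\Gamma_{s,y} = \Gamma^A \otimes 1 + (1-\Gamma^A) \otimes \Gamma^B$,
 \[
  \norm{\chi_y G^0 \Gamma_{s,y}} \leq \norm{\chi_y G^0 (\Gamma^A \otimes 1)} + \norm{\chi_y G^0 (1 \otimes \Gamma^B)}.
 \]
 By symmetry it suffices to treat the first term. Let $\lambda_k$ be the eigenvalues of $H_{s,y_B}^B$, and let $P_k$ be the
 corresponding mutually orthogonal rank one projections. Then
 \begin{equation}
  \label{eq:tensor}
  \chi_y G^0 (\Gamma^A \otimes 1)
  = (1 \otimes \chi_{y_B}) \sum_k \bigl( \chi_{y_A} G_{s,y_A}^A(E - \lambda_k) \Gamma^A \bigr) \otimes P_k.
 \end{equation}
 Put $\lambda_* := E_0 - \inf\Sigma_A + 1$. By~\eqref{eq:weyl}, at most $Cs^{nd}$ of the $\lambda_k$ are less than or equal to
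 $\lambda_*$. We sort the indices into three classes.

 (a) \emph{$\lambda_k > \lambda_*$.} Then $E - \lambda_k \leq \inf\sigma(H_{s,y_A}^A) - 1$, and~\eqref{eq:CT} gives
 $g_{s,y_A}^A(E-\lambda_k) \leq C\ee^{-cs}$.

 (b) \emph{$\lambda_k \leq \lambda_*$ and $\dist(\lambda_k,\Sigma_B) < \eps'/2$.} Choose $\lambda \in \Sigma_B$ and
 $E' \notin \Sigma_J$ with $\abs{\lambda - \lambda_k} < \eps'/2$ and $\abs{E' - E} < \eps'/2$. By Lemma~\ref{lem:spectrum},
 $E' - \lambda \notin \Sigma_A$. Since also $\lambda_k \geq \inf\Sigma_B$, we have $E - \lambda_k \in \cE_A(E_1,\eps')$. Now
 condition on $H_{s,y_B}^B$ and apply the hypothesis for $A$. Outside an event of probability $Cs^{nd}\exp(-s^{\zeta'})$, we get
 $g_{s,y_A}^A(E-\lambda_k) \leq \exp(-s^{\zeta'})$ for all $k$ in this class.

 (c) \emph{$\lambda_k \leq \lambda_*$ and $\dist(\lambda_k,\Sigma_B) \geq \eps'/2$.} Such eigenvalues are created by the boundary
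 condition. The eigenfunction is a solution in $\Lambda_s(y_B)$ at an energy away from $\sigma(H_\omega^B)$, so~\eqref{eq:gapdecay}
 gives $\norm{\chi_{y_B} P_k} \leq C\ee^{-cs}$, with constants depending on $\eps'$. Also,
 $\norm{G_{s,y_A}^A(E-\lambda_k)} \leq \norm{G^0} \leq 2\theta^{-1}$.

 For classes (a) and (b), the sum in~\eqref{eq:tensor} is orthogonal, and its norm is the supremum of the norms of its terms. For
 class (c) we use the triangle inequality. Outside the event in (b), the norm of~\eqref{eq:tensor} is therefore at most
 \[
  C\ee^{-cs} + \exp(-s^{\zeta'}) + C s^{nd} \theta^{-1} \ee^{-cs} \leq \tfrac14 s^{-nd-1}
 \]
 for large $l$, because $\theta^{-1}$ grows polynomially in $s$. Together with~\eqref{eq:perturb}, this proves~\eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
 We use induction on $n$. If $n \geq 2$, the induction hypothesis provides $\eps'$ and $\zeta'$ as in Lemma~\ref{lem:split}, since
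 the statement of the theorem remains true when $\eps$ and $\zeta$ are decreased. If $n = 1$, there are no split points, and we set
 $\eps' := 1$ and $\zeta' := 1/9$. Put
 \[
  p := 4M(nd+1), \qquad \zeta := \frac{\zeta'}{16M}, \qquad l(L) := \lfloor L^{1/(3M)} \rfloor.
 \]
 For a fixed $E \in \cE_J(E_0,\eps'/2)$, let $\mathcal P(l)$ be the statement
 \[
  \PP [ \Lambda_l(y) \text{ is not good} ] \leq l^{-p} \quad \text{for all } y \in \ZZ^{nd}.
 \]

 Let $L$ be large, write $l = l(L)$, and assume $\mathcal P(l)$. Let $F_y$ be the event that $\Lambda_l(y)$ is not good if $y$ is not
 $l$-split, and let $F_y := \emptyset$ otherwise. Put $r := n l^M + l + \rho$, so that $l \leq r \leq L^{1/2}$. For every $i$, the
 event $F_y$ depends only on the $\omega_j$ with $\abs{j - y_i} \leq r$. Its conditional probability in
 Lemma~\ref{lem:amplify}\,(ii) therefore equals $\PP[F_y]$, which is at most $l^{-p} \leq L^{-nd-1}$.

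 The event $F$ in Lemma~\ref{lem:amplify} can occur only if the cube at some $l$-split point is not good. With
 Lemma~\ref{lem:split}, we conclude that for all $x$
 \begin{equation}
  \label{eq:step}
  \PP \bigl[ g_{L,x}(E) > \exp(-L^{1/9}) \bigr]
  \leq \exp(-L^{1/9}) + (2L+1)^{nd} \exp(-l^{\zeta'/4}) \leq \exp(-L^\zeta).
 \end{equation}
 In particular, $\mathcal P(L)$ holds if $L$ is large.

 Choose $L_0$, independently of $E$, such that this step is valid for all $L \geq L_0$ and such that Proposition~\ref{prop:ISE}
 applies at all scales greater than or equal to $l(L_0)$. Let $\eps := \min\{\eps'/2, L_0^{-1/2}\}$ and $E \in \cE_J(E_0,\eps)$. By
 Proposition~\ref{prop:ISE}, $\mathcal P(l)$ holds for $l(L_0) \leq l \leq L_0$. By induction on $L$, \eqref{eq:step} holds for all
 $L \geq L_0$. Since $\zeta \leq 1/9$, the theorem follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
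\label{sec:dynamical}

Passing from a fixed energy to all energies by means of a two-cube Wegner estimate is an idea from~\cite{ETV11,Chu14}. The version
below works directly with spectral projections in infinite volume.

Let $J = \{1,\dots,N\}$, and take $\eps$ and $\zeta$ from Theorem~\ref{thm:fixed}. Then $I = \Sigma \cap \cE_J(E_0,\eps)$ is bounded.
The norm in~\eqref{eq:main} is at most $1$, so we may assume that $R := \dH(x,y)$ is large. Taking adjoints if necessary, we may also
assume that there is $i$ with $\abs{x_i - y_k} \geq R$ for all $k$. Put
\[
 L := \lfloor (R-1)/2 \rfloor - \rho, \qquad \delta := \exp(-L^\zeta/8).
\]
Partition $I$ into at most $C\delta^{-4}$ non-empty Borel sets $I_m$ of diameter at most $\delta^4$, and pick $E_m \in I_m$. Consider
the event on which
\begin{enumerate}[(i)]
 \item $g_{L,x}(E_m) \leq \delta^8$ and $g_{L,y}(E_m) \leq \delta^8$ for all $m$;
 \item no eigenvalue $\lambda \leq E_0 + 1$ of $H_{L,y}$ is within $2\delta$ of $\sigma(H_{L,x})$.
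\end{enumerate}
By Theorem~\ref{thm:fixed}, (i) fails with probability at most $C\delta^4$. The operator $H_{L,y}$ does not depend on the $\omega_j$
with $\abs{j - x_i} \leq L + \rho$. Hence, by Lemma~\ref{lem:wegner} and~\eqref{eq:weyl}, (ii) fails with probability at most
$C L^{(2N+1)d} \delta^\tau$.

Suppose that (i) and (ii) hold. Let $I'$ be the union of those $I_m$ for which $\dist(E_m,\sigma(H_{L,x})) > \delta$, and let
$I'' := I \setminus I'$. By (ii), $\dist(E_m,\sigma(H_{L,y})) > \delta$ whenever $I_m \subset I''$.

Let $I_m \subset I'$, and let $\psi \in \Ran\chi_{I_m}(H_\omega)$ be normalized. Then $f_m := (H_\omega - E_m)\psi$ has norm at most
$\delta^4$. By~\eqref{eq:cutoff},
\[
 \norm{\chi_x \psi} = \norm{ \chi_x G_{L,x}(E_m) (\phi f_m + h) } \leq \delta^{-1} \delta^4 + C\delta^8 \leq C\delta^3.
\]
Summing over $m$ gives
\[
 \norm{\chi_x \chi_{I'}(H_\omega)}^2
 \leq \sum_{m \colon I_m \subset I'} \norm{\chi_x \chi_{I_m}(H_\omega) \chi_x}
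 \leq C\delta^{-4}\delta^6 = C\delta^2.
\]
In the same way, $\norm{\chi_{I''}(H_\omega)\chi_y} \leq C\delta$. So, whenever $\norm{f}_\infty \leq 1$,
\[
 \norm{\chi_x f(H_\omega)\chi_I(H_\omega)\chi_y}
 \leq \norm{\chi_x\chi_{I'}(H_\omega)} + \norm{\chi_{I''}(H_\omega)\chi_y} \leq C\delta.
\]
The supremum over $f$ is measurable, because it can be taken over a countable family of continuous functions. Its expectation is at
most $CL^{(2N+1)d}\delta^\tau$. This proves~\eqref{eq:main}, with a smaller value of $\zeta$.

Since $\dH(x,y) \geq \abs{x} - \abs{y}$, summing~\eqref{eq:main} over $x$ shows that, for every $y$,
\begin{equation}
 \label{eq:sum}
 \EE \Bigl[ \sum_{x \in \ZZ^{Nd}} \exp(\abs{x}^{\zeta/2}) \sup_{\norm{f}_\infty \leq 1}
 \norm{\chi_x f(H_\omega)\chi_I(H_\omega)\chi_y} \Bigr] < \infty.
\end{equation}
This implies~\eqref{eq:moments}. By the RAGE theorem, see~\cite[Section~5.4]{CFKS87}, the spectrum in $I$ is almost surely pure
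point. Finally, the sum in~\eqref{eq:sum} is almost surely finite for all $y$. Taking $f = \chi_{\{\lambda\}}$, we see that
$\chi_{\{\lambda\}}(H_\omega)\varphi$ has stretched exponential decay for every $\lambda \in I$ and every compactly supported
$\varphi$. These vectors are dense in the eigenspace, and the Gram--Schmidt procedure gives the required basis. \qed

\begin{remark}
 (1) The induction on the number of particles, and the distinction between split and non-split cubes, are due to Chulaevsky and
 Suhov~\cite{CS09b}. Tolerating several bad subcubes is familiar from~\cite{vDK89,GK01}. The new point is that
 Lemma~\ref{lem:amplify} also applies to strongly dependent subcubes, provided that each of them moves one particle into a new
 region. This makes the weak bound on resonances in Lemma~\ref{lem:split} sufficient.

 (2) In~\cite{ST20}, the spacing of the favourable sites grows with $L$, and an explicit unique continuation constant is weighed
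 against the large deviation bound. In Proposition~\ref{prop:ISE}, the spacing is large but fixed, and the threshold $\eta$ shrinks
 instead. This uses the H\"older continuity of $\mu$. In exchange, it allows Coulomb singularities and $d = 1$.

 (3) H\"older continuity is also essential in Lemma~\ref{lem:wegner}. For one particle, localization is known for Bernoulli
 variables, both in the continuum~\cite{BK05,GK13} and, as shown recently in all dimensions, on the lattice~\cite{LLZ26}. Our
 argument does not cover interacting particles in a Bernoulli potential.
\end{remark}

\end{document}
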